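\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\def\qed{\hfill$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fr}{{\rm fr}}
\let\phi=\varphi
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}

\title{Scaling limits of directed polymers in strong disorder, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the directed polymer on $\Z_+\times\Z^d$ with Gaussian weights, at
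any fixed temperature where the quenched and annealed free energies differ.
For every $d\ge1$, we show that the centred point-to-point free energy, rescaled
in time, space and height, has subsequential limits for locally uniform
convergence. This holds along a set of scales of density arbitrarily close to one.
Each limit is a continuous, non-Gaussian random field with independent increments
that obeys the max-plus composition law. It is thus an analogue of the directed
landscape in dimension $1+d$. No integrability or curvature assumption is used.
\\[.3cm]{\bf Short Title:} Scaling limits of polymers in strong disorder
\\[.3cm]{\bf Keywords:} Directed polymers in random environment, strong disorder,
KPZ universality class, directed landscape.
\\[.3cm]{\bf AMS subject classifications:} 60K37, 82B44
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Comets, Popov and Vachkovskaia \cite{CPV} counted the oriented paths of length $n$
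that meet a prescribed proportion of open sites. The generating function of these
counts is the partition function $Z_n$ of a directed polymer, and the free energy
$\phi=\lim n^{-1}\ln Z_n$ gives their exponential order. The sharp results of
\cite{CPV} lie within weak disorder, where $\ln Z_n-n\phi$ converges without
normalization. Our subject is the term that follows $n\phi$ at all other temperatures.

There, this term is expected to be described by a continuum object, the
Kardar--Parisi--Zhang fixed point in dimension $1+d$; see \cite{BKh} for a
discussion. For $d=1$ the object is the directed landscape \cite{DOV}, which has been
obtained as the limit of exactly solvable models \cite{DV}. For $d=2$, nontrivial
limits are known when the disorder is sent to zero at a critical rate
\cite{CSZ,KPZ2}. For general lattice models, the classical bounds on fluctuations
\cite{NP,AZ} do not identify a scale. Concentration at the true scale is known for
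rotationally invariant planar first-passage percolation \cite{BSS,ABR}. To our
knowledge, no nontrivial scaling limit, even a subsequential one, was known
in strong disorder at fixed temperature for any $d\ge2$.

We construct such limits for Gaussian weights, a case mentioned in \cite{CPV}, in
every dimension and throughout strong disorder. The result is a counterpart
of the tightness theorem for Liouville first-passage percolation \cite{DDDF}.
The scales are defined implicitly by the model, and the work consists in showing that
one height, one length and one width govern everything at once.

The main step is to show that the length grows at most polynomially with the height.
We cut the environment at a random time and insert a favourable slab where the polymer
passes. This raises the free energy, and it changes the law of the environment by a
controlled factor. If fluctuations grew too slowly, the time of the insertion could be
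read off from the new environment, and it would carry more information than that
factor allows. A second argument shows that the polymer must bend at most scales.
Since a Lipschitz path cannot bend much at many scales, this replaces the missing
curvature of the shape function.

Several ingredients are borrowed. Cutting paths at exits from a region of small
deficit is Alexander's method \cite{Al}. The use of Ehrhard's inequality for tails of
convex functions follows \cite{PV}. Rare favourable stretches are as in \cite{GT}.
Multiscale path counting combined with a change of measure and the van den
Berg--Kesten inequality also underlies the recent work on planar limit shapes
\cite{OAI,JRS}.

\subsection{Notations and results}

Let $\LL=\{(t,x)\in\Z\times\Z^d:\ t+x_1+\dots+x_d\text{ is even}\}$, and let $|x|$
be the maximum norm. A path is a sequence in $\LL$ with increments $(1,\pm e_i)$.
The weights $\eta(z)$, $z\in\LL$, are independent standard normal variables. For
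$\beta>0$ put
$$
Z_n=\sum_{S}\exp\Big\{\beta\sum_{t=1}^n\eta(t,S_t)\Big\},\qquad
\phi=\lim_{n\to\infty}\frac1n\E\ln Z_n,
$$
where the sum is over paths of length $n$ from the origin; see \cite{CSY}. We assume
throughout that
\begin{equation}\label{eq:strong}
\kappa:=\ln(2d)+\beta^2/2-\phi>0 .
\end{equation}
This holds for all $\beta>0$ when $d=1,2$ \cite{CV,La}. For $d\ge3$ it holds exactly
outside weak disorder \cite{JL}. The centred point-to-point quantities are
$$
Z(u,v)=\sum_{\text{paths from $u$ to $v$}}\ \exp\Big\{\sum_{z\in\text{path},\ z\ne u}
(\beta\eta(z)-\phi)\Big\},\qquad F(u,v)=\ln Z(u,v).
$$
Let $a_k=2^k$. Given integers $T_k,w_k$, write $[s,x]_k$ for the point
$(sT_k,xw_k)$ rounded down to $(2\Z)^{1+d}$, and set
$$
\cL_k(s,x;t,y)=a_k^{-1}F\big([s,x]_k,[t,y]_k\big),\qquad s<t,\quad x,y\in\R^d .
$$

\begin{theo}\label{th:main}
Let $d\ge1$ and assume (\ref{eq:strong}). There are integers $T_k,w_k$ such that, for
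every $\eps>0$, the following holds for a set $\cK$ of integers of lower density at
least $1-\eps$.
\begin{enumerate}
\item Along $\cK$ we have $w_k\to\infty$, $w_k/T_k\to0$ and
$T_k^{\,c}\le a_k\le CT_k^{1/2}$, for some $c,C>0$.
\item Every sequence tending to infinity in $\cK$ has a subsequence along which $\cL_k$
converges in law, uniformly on compact subsets of $\{s<t\}$, to a continuous
real-valued field $\cL$.
\item Almost surely, for all $s<t<r$ and all $x,z$,
$$
\cL(s,x;r,z)=\max_{y\in\R^d}\big\{\cL(s,x;t,y)+\cL(t,y;r,z)\big\}.
$$
\item The restrictions of $\cL$ to disjoint time intervals are independent. The law of
$\cL$ is invariant under translations of $\R^{1+d}$ and under the symmetries of $\Z^d$.
\item Each $\cL(s,x;t,y)$ has all moments and is unbounded above. In particular it is
not deterministic. The field $\cL$ is not Gaussian.
\end{enumerate}
\end{theo}

For the partition function itself we obtain the following.

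\begin{theo}\label{th:Zn}
Along a subsequence as in Theorem \ref{th:main}, for every $t>0$ and
$n=\lfloor tT_k\rfloor$,
$$
\frac{\ln Z_n-n\phi}{a_k}\ \longrightarrow\ \max_{y\in\R^d}\cL(0,0;t,y)
$$
in law and with all moments. The limit is not deterministic. Hence the standard
deviation of $\ln Z_n$ is of the exact order $a_k$ along $\cK$.
\end{theo}

\begin{rem}\rm
We do not prove that the limit is unique or scale invariant, nor that the scales are
pure powers. The Gaussian law is used in an essential way, through Ehrhard's
inequality, so the Bernoulli field of \cite{CPV} is not covered.
\end{rem}

\begin{conj}
Theorems \ref{th:main} and \ref{th:Zn} hold for Bernoulli weights whenever the
quenched and annealed free energies differ.
\end{conj}

\section{Polynomial scales}

\subsection{Preliminaries}

Constants $C,c$ depend on $d,\beta$, and on other parameters only when stated.
We write $X\lesssim Y$ for $X\le CY$, and $X_-=\max(-X,0)$. The letter $G$ denotes a
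standard normal variable. We use the norm
$\|X\|_{\psi_2}=\inf\{b:\E e^{X^2/b^2}\le2\}$, for which a maximum of $n$ variables
costs a factor $C\sqrt{1+\ln n}$.

Put $F(v)=F(0,v)$ and $F_n=\ln Z_n-n\phi$. We write $F^r(u,v)$ when only the paths
staying within distance $r$ of their initial position are counted. Clearly
$F(u,v)+F(v,z)\le F(u,z)$. The sequence $\E F_n$ is superadditive and $o(n)$, so
$\E F(n,y)\le\E F_n\le0$. By Gaussian concentration, $F_n/n\to0$ in $L^1$ and
$\max_y\E F(n,y)=o(n)$. Reflection then gives $\E|F(2n,0)|=o(n)$.

We use three classical inequalities.
\begin{itemize}
\item {\it Harris.} Increasing functions of the weights are positively correlated.
Hence a law with increasing (decreasing) density is stochastically larger (smaller)
than the product law.
\item {\it van den Berg--Kesten} \cite{BK}. Let $X_{l,J}$ be finitely many increasing
functions, with $X_{l,J}$ depending only on the weights in the time interval $J$. The
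maximum of $\sum_lX_{l,J_l}$ over disjoint intervals $J_l$ is stochastically smaller
than a sum of independent copies of the variables $\max_JX_{l,J}$.
\item {\it Ehrhard} \cite{Eh,PV}. A convex function $X$ of finitely many weights has
the law of $q(G)$, with $q$ convex and nondecreasing. We put $\sigma(X)=q'(0+)$.
\end{itemize}

\begin{lmm}\label{lem:ehr}
Let $X$ be a convex function of finitely many weights, with $\E X\le0$.
\begin{itemize}
\item[(a)] If $\E X_-\le a$, then $X$ stochastically dominates $-2a+\sigma(X)G$, and
$\sigma(X)\lesssim a$.
\item[(b)] If $\E(y-X)_+\ge b$ and $\IP(X\ge y)\ge e^{-I}$ with $I\ge1$, then
$\IP(X\ge y+Kb)\ge e^{-CK^2I}$ for all $K\ge1$.
\item[(c)] If $\E e^{X/a}\le C_0$ and $\E X_-\ge b$, then $\E e^{X/(2a)}\le Ce^{-cb/a}$,
where $C$ depends on $C_0$.
\end{itemize}
\end{lmm}

\noindent{\it Proof:}
(a) Markov's inequality gives $q(0)\ge-2a$, and $q$ lies above its tangent at $0$.
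The bound on $\sigma(X)$ follows from $\E X_+\le a$.

(b) There is $z\in[1,C\sqrt I]$ with $q(z)\ge y$. With $s=q'(z+)$ we have
$q(x)\ge y-s(z-x)_+$, so $b\le s(z+1)$. Therefore $q(z+K(z+1))\ge y+Kb$.

(c) Apply (b) with $y=-b/2$, with $b/2$ in place of $b$, and with $K=4$. Since
$\IP(X\ge3b/2)\le C_0e^{-3b/(2a)}$, we get $\IP(X\ge-b/2)\le Ce^{-cb/a}$. Conclude by
the Schwarz inequality.
\qed

For $\theta>0$ and $p\ge0$ define
$$
\Lambda(\theta,p)=\sup_{s\ge1,\,y}\frac1s\Big(\ln\E e^{\theta F(s,y)}+p|y|\Big),\qquad
\Lambda(\theta)=\Lambda(\theta,0),\qquad \tau(a)=\frac1{\Lambda(1/a)} .
$$
We have $0\le\Lambda(\theta)\le\beta^2\theta^2/2$ by Jensen's inequality and Gaussian
concentration, and $\Lambda(\theta)/\theta$ is nondecreasing. So $\tau$ is
superadditive, with $2a^2/\beta^2\le\tau(a)\le\infty$.

\subsection{Definition of the scales}

Let $a>0$ and let $T\le\tau(a)$ and $w$ be nonnegative integers. A {\it link} is a vector
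$v=(s,y)$ with $0\le s\le T$ and $\E F^{3w}(v)_-\le a$. The pair $(T,w)$ is
{\it $a$-admissible} if the times of the links take all the values $0,\dots,T$, and
their first space coordinates take all the values $0,\dots,w$.

The set of links is invariant under the symmetries of $\Z^d$. Adding a link to a
reflected copy shows that, for an admissible pair, two links suffice to form
$(2s,0)$ for any $s\le T$. They also suffice to form $(2s,\pm2me_i)$ for any $m\le w$,
with some $s\le T$.

\begin{lmm}\label{lem:box}
There is a largest $a$-admissible pair $(T(a),w(a))$. Both coordinates are
superadditive in $a$, and $w(a)\le T(a)$. As $a\to\infty$ we have $w(a)\to\infty$,
$T(a)/a\to\infty$ and $\ln T(a)\lesssim a$.
\end{lmm}

\noindent{\it Proof:}
The coordinatewise maximum of two $a$-admissible pairs is $a$-admissible. The sum of an
$a$-admissible and a $b$-admissible pair is $(a+b)$-admissible. For $a\ge1$, let
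$l=\lceil20a\rceil$. Let $p=e^{-Cl}$ be the probability that $\beta\eta-\phi\ge1$
all along a fixed path from $0$ to $(2l,0)$, and let $n=\lfloor1/(2p)\rfloor$.

Suppose that an admissible pair has $T\ge ln$. For $j<n$, consider the event that the
translate of this path by $(2lj,0)$ is favourable in the above sense, and that $F\ge-8a$
both from $0$ to its start and from its end to $(2ln,0)$. Each such event has
probability at least $p/2$, and any two of them at most $p^2$. Their union has
probability at least $3/32$, and on it $F(2ln,0)\ge24a$. This contradicts
$\E F(2ln,0)_+\le\E F(2ln,0)_-\le2a$. Thus $\ln T\lesssim a$.

Straight paths give $w(a)\ge ca$ for large $a$. Repeating a fixed vector $(2l,0)$ with
$\E F(2l,0)_-/l$ small gives $T(a)/a\to\infty$.
\qed

From the definition and from maximality, with $T=T(a)$ and $w=w(a)$,
\begin{gather}
\E e^{F(s,y)/a}\le e^{s/T}\quad\text{for all }(s,y),\label{eq:tail}\\
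\E F^{3w}(s,y)_->a\quad\text{if }s\le T,\ |y|=w+1,\ \text{ or if }s=T+1\le\tau(a).
\label{eq:max}
\end{gather}
The scales in Theorem \ref{th:main} are $T_k=T(a_k)$ and $w_k=w(a_k)$. We call $k$ a
{\it level}. Levels start at some $k_0$ for which $T_{k_0},w_{k_0}\ge2$ and single steps
are links. Put $H_k=\ln(T_kw_k^d)$ and $H_{k_0-1}=H_{k_0}-1$. The aim of this section is
the following.

\begin{prop}\label{prop:poly}
$H_k\lesssim k$.
\end{prop}

Let $D_k^m=\{(s,y)\in\LL:|s|\le mT_k,\ |y|\le mw_k\}$ and $D_k=D_k^1$. We shall use:
\begin{equation}\label{eq:links}
\text{if $v\in D_k^m$, then $v+(4dmT_k,0)$ is a sum of at most $9dm$ links of level $k$.}
\end{equation}
Indeed, $2dm$ links and $d$ single steps produce the space coordinates in time at most
$2dmT_k+d$. The remaining time is even and is filled with pairs of links.

Let $\sigma_k$ be the largest value of $\sigma(F^{3w_k}(v))$ over the links of level
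$k$. Define
\begin{gather*}
\Sigma_k=\max_{j\le k}2^{(k-j)/2}\sigma_j,\qquad
h_k=\sum_{j\le k}2^{-(k-j)/2}(H_j-H_{j-1}),\\
A_k=a_k+\Sigma_k\sqrt{h_k},\qquad \Pi_k=\sum_{j\le k}(16dT_j,0).
\end{gather*}
Note that $\ln2\le h_k\lesssim a_k$, and that the time coordinate of $\Pi_k$ lies in
$[16dT_k,32dT_k]$.

\begin{lmm}\label{lem:conn}
For each level $i$ there are nonnegative decreasing functions $U,U'$ of the weights such
that, for all $v\in D_i^4$,
$$
F(-\Pi_i,v)\ge-U,\qquad F(v,\Pi_i)\ge-U' .
$$
These bounds use only paths within distance $Cw_i$ of the time axis. For every $k\ge i$,
$$
\|U\|_{\psi_2}+\|U'\|_{\psi_2}\lesssim2^{-(k-i)/4}A_k .
$$
\end{lmm}

\noindent{\it Proof:}
Choose $\cC_j\subset D_j^4$ with $D_j^4\subset\cC_j+D_{j-1}^4$ and
$|\cC_j|\lesssim e^{H_j-H_{j-1}}$, and take $\cC_{k_0}=D_{k_0}^4$. Then
$v=c_i+\dots+c_{k_0}$ with $c_j\in\cC_j$. By (\ref{eq:links}), $c_j+(16dT_j,0)$ is a sum
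of at most $36d$ links. Concatenate these links from $-\Pi_i$ in the order of decreasing
$j$. As $v$ varies, at most $e^{C(H_i-H_{j-1})}$ translated links of level $j$ occur.
Let $U$ be $36d$ times the sum over $j$ of the largest negative part among them. By
Lemma \ref{lem:ehr}(a),
$$
\|U\|_{\psi_2}\lesssim\sum_{j\le i}\Big(a_j+\sigma_j\sqrt{H_i-H_{j-1}}\Big).
$$
Now use $\sigma_j\le2^{-(k-j)/2}\Sigma_k$ and $H_i-H_{j-1}\le2^{(k-j)/2}h_k$. For $U'$,
reverse the order of the links.
\qed

We use the letters $U,U'$ also for translates of these variables.

\subsection{Favourable regions}

Fix a level $i$, integers $\ell>T_i$ and $\rho>w_i$, and a threshold $b\in(0,\infty]$.
We cut a path from the origin into pieces. Put $z_0=c_0=0$. Given
$z_l\in c_l+D_i$, let $z_{l+1}$ be the first later point $z$ of the path at which one of
the following occurs, tested in this order, where $z-c_l=(s,y)$:
\begin{itemize}
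\item {\it top}: $s=\ell$;
\item {\it side}: $|y|=\rho$;
\item {\it high}: the paths from $z_l$ to $z$ that were not cut earlier have total
weight at least $e^b$.
\end{itemize}
For each of the three types, cover the set of possible values of $z_{l+1}-c_l$ by
translates $c+D_i$, with centres $c=(s_c,y_c)$ in that set. Call the centres
{\it labels}. They can be chosen to form a set $\cC$ with
$|\cC|\lesssim(\ell/T_i)(\rho/w_i)^d$. Let $c_{l+1}-c_l$ be a label of the right type
whose translate contains $z_{l+1}-c_l$.

For $z\in D_i$ and $z'\in c+D_i$, let $Y(z,z')$ be the logarithm of the weight of the
paths from $z$ to $z'$ with positions in $[-\rho,\rho]^d$. Let $Y_c$ be its maximum over
these pairs. By Lemma \ref{lem:conn},
\begin{equation}\label{eq:Yc}
F^r(c+2\Pi_i)\ge Y_c-U-U'\qquad\text{for }r\ge\rho+Cw_i,
\end{equation}
after translating the left side by $-\Pi_i$. The pieces from $z$ to $z'$ have total
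log-weight at most
$$
\min\{Y(z,z'),\ b+C+\beta\eta(z')\}.
$$
Let $M_c$ be the maximum of this increasing function over the pairs $(z,z')$. For a high
label we discard the pairs with $Y(z,z')<b$.

\begin{lmm}\label{lem:skel}
Let $0<\theta\le1$, $p\ge0$ and $\gamma\in\R$. If
\begin{equation}\label{eq:skel}
\sum_{c\in\cC}|D_i|^\theta\,e^{p|y_c|-\gamma s_c}\,\E e^{\theta M_c}\le\frac12,
\end{equation}
then $\Lambda(\theta,p)\le\gamma$.
\end{lmm}

\noindent{\it Proof:}
Split $Z(0,(s,y))$ according to the sequence of labels, and use that
$x\mapsto x^\theta$ is subadditive. For $n$ given labels, bound the sum over the cut
points by $|D_i|^n$ times its largest term. The pieces occupy disjoint time intervals, so
the van den Berg--Kesten inequality applies. The last, incomplete piece stays in a fixed
box. Summing over $n$ gives $\E e^{\theta F(s,y)}\le C'e^{\gamma s-p|y|}$, with $C'$
independent of $(s,y)$. Since $\E e^{\theta F(mv)}\ge(\E e^{\theta F(v)})^m$, we may take
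$C'=1$.
\qed

\begin{lmm}\label{lem:boost}
Let $K\ge1$. For all large $k$ there are $v=(s,y)$ with $0<s\le T_k+1$, and numbers
$x,I$, such that
$$
\E\min\big(1,e^{F^{3w_k}(v)-x}\big)\ge e^{-I},\qquad x-I\ge KA_k,\qquad 0\le I\le C_Kh_k .
$$
\end{lmm}

\noindent{\it Proof:}
Drop the index $k$, and let $\eps=\eps(K)$ be small.

{\it Case 1: $h\ge\eps A$.} By (\ref{eq:strong}), $\E Z(0,(2l,0))\ge2$ for some fixed
$l$. A product $P$ of $m$ consecutive copies of this variable has $\E P\ge2^m$ and
$\E P^2\le e^x$, with $x=Cm$. Hence
$\E\min(P,e^x)\ge\E P-e^{-x}\E P^2\ge2^{m-1}$. Take $m=\lceil KA/\ln2\rceil+1$ and
$I=x-(m-1)\ln2$. Both $I$ and the length $2lm$ are at most $CKh/\eps$. This is less than
$T$ for large $k$, because $h\lesssim a$ and $T/a\to\infty$.

In the other two cases $h<\eps A$, and it is enough to find $v$ with
\begin{equation}\label{eq:plain}
\IP\big(F^{3w}(v)\ge2KA\big)\ge e^{-CK^2h}.
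\end{equation}
One then takes $x=2KA$ and $I=CK^2h\le KA$.

{\it Case 2: $\Sigma\sqrt h\ge a$.} Concatenate $2^{k-j}$ copies of a link of level $j$
that realizes $\Sigma$. By Lemma \ref{lem:ehr}(a) the result dominates $-2a+\Sigma G$,
which gives (\ref{eq:plain}).

{\it Case 3: $\Sigma\sqrt h<a$, so that $A\le2a$.} Take $i=k-r$, with $r$ a large
constant. Then $\E U,\E U'\le a/32$, $\ln|D_i|\le a/16$, and $T_i/T$ and $w_i/w$ are
small. Cut paths with $\rho=w+1$ and $b=a$, and with $\ell$ such that $c+2\Pi_i$ has time
$T+1$ for top labels. Then $\ell\ge\frac34(T+1)$ and $\ln|\cC|\lesssim h$. Take $p=0$ and
$\theta=C_1h/a$, with $C_1$ a large constant. For small $\eps$ we have
$1/a\le\theta\le1$.

If $T+1\le\tau(a)$, put $\gamma=-1/(T+1)$. Otherwise put $\gamma=\theta a/(T+1)$. In both
cases $\Lambda(\theta)>\gamma$, so (\ref{eq:skel}) fails.

Let $m_c=-a/4$ for side labels, and for top labels when $T+1\le\tau(a)$. Let $m_c=a/4$
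for the other labels. Suppose that $\IP(Y_c\ge m_c)\le e^{-4\theta a}$ for all $c$. Values
$M_c>3a$ require a weight $\eta(z')\ge ca$, and they contribute at most $e^{-a}$ to
$\E e^{\theta M_c}$. Thus
$$
\E e^{\theta M_c}\le e^{\theta m_c}+2e^{-\theta a},
$$
and the first term is absent for high labels. Also $e^{-\gamma s_c}\le e^{1+\theta a/16}$
for all labels, and $e^{-\gamma s_c}\le e^{-3\theta a/4}$ for top labels with $m_c>0$. So
every term of (\ref{eq:skel}) is at most $Ce^{-\theta a/8}$. This is less than
$1/(2|\cC|)$ when $C_1$ is large, a contradiction.

Hence $\IP(Y_c\ge m_c)\ge e^{-Ch}$ for some $c$. Put $X=F^{3w}(c+2\Pi_i)$. By
(\ref{eq:Yc}) and Harris' inequality, $\IP(X\ge m_c-a/8)\ge e^{-Ch}$. Moreover
$\E(m_c-a/8-X)_+\ge a/8$. This follows from (\ref{eq:max}) if $m_c<0$, and from
$\E X\le0$ if $m_c>0$. Lemma \ref{lem:ehr}(b) now gives (\ref{eq:plain}).
\qed

\subsection{Proof of Proposition \ref{prop:poly}}

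The key estimate is the next lemma. Its constant does not depend on $M$.

\begin{lmm}\label{lem:insert}
There is $C$ such that, for every $M\ge2$ and all large $k$,
$$
\ln T(Ma_k)-\ln T_k\le C(h_k+M^2).
$$
\end{lmm}

We deduce the proposition first, and prove the lemma afterwards.
\medskip

\noindent{\it Proof of Proposition \ref{prop:poly}.}
Take $M=2^l$ and sum over large $k\le n$. The left side is at least $l\ln T_n-C_l$. Since
$\sum_{k\le n}h_k\lesssim H_n\le(d+1)\ln T_n$, the right side is at most
$C\ln T_n+C4^ln$. Choosing $l>C+1$ gives $\ln T_n\lesssim n$.
\qed

\noindent{\it Proof of Lemma \ref{lem:insert}.}
Write $a,A,h$ for $a_k,A_k,h_k$, and let $(L,0)=2\Pi_k$. We choose a small $\delta$, then
a large $\lambda$, then a large $C_*$, all independent of $M$ and $k$. An event is called
{\it likely} if it fails with probability at most $C\delta$ for large $k$. Put
$$
n=\lceil C_*(h+M^2)\rceil,\qquad N=64^n .
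$$
We assume $2NL\le T(Ma)$ and derive a contradiction. This proves the lemma, as
$L\lesssim T_k$.
\medskip

{\it Step 1: inserting a slab.} We have $-2Ma\le\E F(tL,0)\le0$ for $t\le2N$. So there is
$t\in[N,2N)$ with
$$
\E F((t+1)L,0)-\E F(tL,0)\le2Ma/N\le2a .
$$
Take an ``old'' environment on the times $(0,tL]$. Let $Z^\circ=e^{F^\circ}$ be its
partition function from $0$ to $(tL,0)$, let $\mu^\circ$ be the corresponding measure on
paths, and let $S^\circ$ be a sample from $\mu^\circ$. Let $\mu_i^\circ$ be the law of the
position at time $iL$.

Let $j$ be uniform on $\{0,\dots,N-1\}$ and independent of the above. Insert an
independent slab of thickness $L$ after time $jL$, and delay the later weights by $L$.
The result is the ``fresh'' environment, whose law given $j$ is $\IP$. Let
$Z^\fr=e^{F^\fr}$ be its partition function from $0$ to $((t+1)L,0)$.

Let $\zeta_x$ be the weight of the paths that cross the slab from position $x$ to
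position $x$. Then $Z^\fr/Z^\circ\ge\sum_x\mu_j^\circ(x)\zeta_x$, and
$\E(\ln\zeta_x)_-\lesssim a$. By Jensen's inequality and the choice of $t$, for each
value of $j$,
\begin{equation}\label{eq:ins}
\E|F^\fr-F^\circ|\lesssim a .
\end{equation}

{\it Step 2: entropy of the old path.} We claim that the Shannon entropy ${\rm Ent}$
satisfies
\begin{equation}\label{eq:ent}
\E\,{\rm Ent}(\mu_j^\circ)\lesssim a\qquad\text{for each }j<N .
\end{equation}
Let $\xi_x$ be the weight from $x$ to $x$ over the first $2l$ steps of the slab, where
$l_0\le l\le L/2$ and $l_0$ is a large constant. By (\ref{eq:strong}),
$\E\xi_x\ge e^{\kappa l}$. Also $\E\xi_x^2\le e^{Cl}$, and the range of dependence is
$2l$. So there is $C_1\ge2$ with the following property. If a probability $\nu$ has all
its atoms at most $e^{-C_1l}$, then $\sum\nu(x)\xi_x\ge e^{\kappa l}/2$ with probability
at least $1/2$. Jensen's inequality bounds the negative part of $\ln\sum\nu(x)\xi_x$, and
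also the effect of the remaining $L-2l$ steps. Therefore
$$
\E\ln\sum_x\nu(x)\zeta_x\ge\kappa l/2-Ca .
$$
Let $\delta_l$ be the total mass of the atoms of $\mu_j^\circ$ that are at most
$e^{-2C_1l}$. Let $\Gamma$ be the conditional mean of $F^\fr-F^\circ$ given the old
environment. Applying the last bound to the normalized restriction of $\mu_j^\circ$ to
those atoms, we find
$$
\delta_l\le\max\big(e^{-C_1l},\ e^{\Gamma+Ca-\kappa l/2}\big).
$$
For large $k$ the number of atoms is at most $e^L$, since $\ln N\lesssim C_*(a+M^2)$ and
$L/a\to\infty$. So $\delta_l\le e^{-C_1l}$ for $l>L/2$. Summing over $l$ gives
${\rm Ent}(\mu_j^\circ)\lesssim a+|\Gamma|$, and (\ref{eq:ent}) follows from
(\ref{eq:ins}).
\medskip

{\it Step 3: making the slab favourable.} Put $o=(jL,S^\circ_{jL})$, $o'=o+(L,0)$ and
$z_0=o+\Pi_k$. Write $\mu^\circ(o)$ for the probability of passing through $o$. Let
$$
\cR=z_0+\{(s,y)\in\LL:\ 0<s\le T_k+1,\ |y|\le3w_k\}.
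$$
The sites of $\cR$ and their predecessors lie in $z_0+D_k^4$. Let $U,U'$ be the variables
of Lemma \ref{lem:conn} that connect $o$ to this box and this box to $o'$ in the fresh
slab.

Take $v,x,I$ from Lemma \ref{lem:boost} with $K=100\lambda$. Put
$$
g=96\lambda A,\qquad \Psi=\min\big(1,\ e^{3\lambda A-x}Z^\fr/Z^\circ\big).
$$
Let $p$ be the conditional mean of $\Psi$ given everything except the weights in $\cR$. If
$p\ge e^{-I}/2$, resample these weights with density $\Psi/p$. Otherwise leave them
unchanged. This gives the ``new'' environment. We write $Z$, $F$ and $\mu$ for its
partition functions, their logarithms, and its measure on paths from $0$ to
$((t+1)L,0)$. As $\Psi$ is increasing, we can arrange that the new weights are at least
the fresh ones. Averaging over $o$, we see that
\begin{equation}\label{eq:dens}
\text{given $j$, the new environment has density at most $2e^I$ with respect to $\IP$.}
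\end{equation}

The following event is likely:
\begin{equation}\label{eq:good}
\mu^\circ(o)\ge e^{-\lambda A},\quad U,U'\le\lambda A,\quad
Z^\fr\le e^{\lambda A}Z^\circ,\quad p\ge e^{-I}/2,\quad Z\ge e^gZ^\circ .
\end{equation}
The first three bounds come from (\ref{eq:ent}), Lemma \ref{lem:conn} and
(\ref{eq:ins}). When the first two hold, $\Psi\ge\min(1,e^{X-x})$ with
$X=F^{3w_k}(z_0,z_0+v)$ computed in the fresh slab. This variable depends only on the
weights in $\cR$. So, when $\mu^\circ(o)\ge e^{-\lambda A}$, Harris' inequality shows that
$p$ is at least $e^{-I}$ times the conditional probability of $U,U'\le\lambda A$. This
gives the fourth bound. Given the fourth, the fifth fails with probability at most
$2e^{I}e^{g+3\lambda A-x}\le2e^{-\lambda A}$.

Next we show that the paths through $o$ and $o'$ keep a sizeable share of $Z$. Split a path
that meets $\cR$ at the site $u$ before its first visit and at its last visit $u'$. Writing
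$e$ for the final point,
$$
Z\le Z^\fr+\sum_{u,u'}Z^\fr(0,u)\,Z(u,u')\,Z^\fr(u',e).
$$
By concatenation we have $Z(u,u')\le e^{U+U'}Z(o,o')$ and
$$
Z^\fr(0,u)Z^\fr(u',e)\le e^{U+U'}(Z^\fr)^2/\big(Z^\circ\mu^\circ(o)\big).
$$
There are at most $e^{\lambda A}$ pairs $(u,u')$. So on (\ref{eq:good}) we have
$Z\le e^{\lambda A}Z^\circ+e^{8\lambda A}Z^\circ Z(o,o')$. Consequently
\begin{equation}\label{eq:share}
F(o,o')\ge0.9g,\qquad
\mu(\text{paths through $o$ and $o'$})=\frac{Z^\circ\mu^\circ(o)Z(o,o')}{Z}\ge e^{-10\lambda A}.
\end{equation}

{\it Step 4: the old path is a sample of the new measure, away from the slab.} Call an
index $i<N$ a {\it pin} if a sample $S$ of $\mu$ satisfies, with $\mu$-probability at least
$1-\delta$,
$$
\mu\big(\text{paths disjoint from $S$ during }(iL,(i+1)L]\big)\le e^{-g/2}.
$$
This is a property of the new environment alone.

It is likely that $j$ is a pin. To see this, sample $S$ from $\mu$, and condition on $S$,
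on the weights along $S$, and on everything outside $\cR$. When resampling has taken
place, the remaining weights have density proportional to $\Psi/Z$, where both are
regarded as functions of these weights. This density is decreasing. By Harris' inequality,
the weight of the paths that avoid $S$ in the slab is stochastically at most $Z^\fr$. By
(\ref{eq:ins}) it is at most $e^{\lambda A}Z^\circ$, except with probability $C/\lambda$.
Since $Z\ge e^gZ^\circ$ fails with probability at most $C/\lambda$ as well, Markov's
inequality gives the claim.

Let $m=\lceil4e^I/\delta\rceil$, which is at most $N$. In any environment, at most $2N/m$
pins have no other pin among the $m$ preceding indices. The same holds for the $m$
following indices. By (\ref{eq:dens}), it is likely that there are pins in both
$[j-m,j-1]$ and $[j+1,j+m]$.

Let $S'$ be $S^\circ$ with a point-to-point sample from $o$ to $o'$ inserted. Given the new
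environment, $j$ and $o$, its law is $\mu$ conditioned to pass through $o$ and $o'$. Let
$S$ be an independent sample of $\mu$. On (\ref{eq:share}), the paths $S$ and $S'$ fail to
meet in a given pin with probability at most $\delta+e^{10\lambda A-g/2}$.

Exchange the parts of $S$ and $S'$ before their last meeting at a time $\le jL$, and also
the parts after their first meeting at a time $\ge(j+1)L$. This involution preserves the
joint law. So $S$ is turned into a path $\tilde S$ whose law is $\mu$, given the new
environment and $j$. It is likely that
\begin{equation}\label{eq:agree}
\tilde S=S'\quad\text{at all times $\le(j-m)L$ and at all times $\ge(j+m+1)L$.}
\end{equation}

{\it Step 5: recovering $j$.} For $0\le i<N$ put $\alpha(i)=F(iL,\tilde S_{iL})$. Define
$\alpha^\circ(i)$ in the same way from the old environment and $S^\circ$, with
$\alpha^\circ(-1)=0$. On (\ref{eq:share}) and (\ref{eq:agree}),
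\begin{equation}\label{eq:jump}
\begin{aligned}
\alpha(i)&=\alpha^\circ(i) &&\text{for }i\le j-m,\\
\alpha(i)&\ge\alpha^\circ(i-1)+0.9g-e_i &&\text{for }i>j+m .
\end{aligned}
\end{equation}
Here $e^{-e_i}$ is the $\mu^\circ$-probability of passing through $o$, given the position
$S^\circ_{(i-1)L}$ at time $(i-1)L$. Conditioning lowers entropy, so
$\E[e_i\mid j]\lesssim a$ by (\ref{eq:ent}).

We also have $\E|\alpha^\circ(i)|\lesssim Ma$. Indeed, $\E(F_s)_+\le\E(F_s)_-\le Ma$ for
$s\le T(Ma)$, and $\alpha^\circ(i)$ is at most $F_{iL}$ in the old environment. For the
lower bound, $\alpha^\circ(i)$ equals $F^\circ+\ln\mu_i^\circ(S^\circ_{iL})$ minus the free
energy of the remaining part. The latter is bounded by a time-reversed point-to-line free
energy.

Regard $\{0,\dots,N-1\}$ as the leaves of a $64$-ary tree of intervals, of depth $n$. Let
$f$ be a function on the leaves such that $|f|$ has average at most $R$. Sum, over the
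ancestors of a uniform leaf, the squared largest difference between the averages of $f$ on
two children. With probability at least $1-2\delta$ this sum is at most $C_\delta R^2$. This
is the weak-type bound for the square function. To prove it, stop the martingale of
averages when the average of $|f|$ exceeds $R/\delta$, and use the orthogonality of its
increments.

We apply this to $\alpha^\circ$ and to $\alpha^\circ(\cdot-1)$, which are independent of
$j$. On an interval of size $s$, the averages of these two functions differ by at most
$CMa/s$ in mean, which is summable over the generations. So it is likely that all but
$C_\delta M^2$ ancestors of $j$ have the following property:
\begin{quote}
on every child, the averages of $\alpha^\circ$ and of $\alpha^\circ(\cdot-1)$ are within
$g/20$ of the average of $\alpha^\circ$ on the first child.
\end{quote}
By Markov's inequality, it is also likely that at all but $n/10$ ancestors, $e_i$ has
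average at most $g/20$ on each child to the right of the one containing $j$.

Now we mark some children of each vertex, using only the function $\alpha$. Number the
children $0,\dots,63$, and let $\bar\alpha_0,\dots,\bar\alpha_{63}$ be the averages of
$\alpha$ on them. Mark $0,1,62,63$. Mark another child $c$ if
$$
\bar\alpha_r\le\bar\alpha_0+g/4\ \text{ for }r\le c-2,\qquad
\bar\alpha_r\ge\bar\alpha_0+g/2\ \text{ for }r\ge c+2 .
$$
Two children marked by this rule differ by at most $3$, so at most $8$ children are
marked. By (\ref{eq:jump}), the child containing $j$ is marked at every ancestor that has
the two properties above and whose children have size greater than $m$. At most
$C_\delta(I+1)$ ancestors fail the size condition.

Recall that $I\le C_Kh$, and choose $\delta$ small and $C_*$ large. Then, with probability
at least $1/2$, the leaf $j$ lies in a marked child at $3n/4$ of its ancestors or more. If
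$j$ were independent of the new environment and of $\tilde S$, this event would have
probability at most $2^n8^{-3n/4}$. By (\ref{eq:dens}) we get
$1/2\le2e^I\,2^{-5n/4}$, which is false for large $C_*$.
\qed

\section{Scaling limits}

\subsection{Regular levels}

Call a level $k$ {\it $R$-regular} if $|H_j-H_k|\le R|j-k|$ for all levels $j$. By
Proposition \ref{prop:poly} and the Hardy--Littlewood maximal inequality, the levels that
are not $R$-regular have upper density at most $C/R$. The set $\cK$ of Theorem
\ref{th:main} consists of the $R$-regular levels, with $R=C/\eps$.

From now on $k$ is $R$-regular and large, constants may depend on $R$, and we write
$a,T,w$ for $a_k,T_k,w_k$. For a suitable $R'=CR$ and every fixed $l\ge1$, at least half of
the levels in $[k-2l,k-l]$ are $R'$-regular. Indeed, comparisons with levels at distance
more than $4l$ from $k$ follow from the regularity of $k$. The other comparisons follow
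from the maximal inequality.

We have $h_k\lesssim1$ and $\sigma_j\lesssim a_j$, so $A_k\lesssim a$. By Lemma
\ref{lem:boost}, for every $K$ there is $v=(s,y)$ such that
\begin{equation}\label{eq:boost}
0<s\le T+1,\qquad\IP\big(F^{3w}(v)\ge Ka\big)\ge c_K>0 .
\end{equation}
Note also that $\ln|D_k|\lesssim k=o(a)$.

\begin{lmm}\label{lem:conf}
For all $(s,y)$, $\ \E e^{F(s,y)/(2a)}\le\exp\{Cs/T-c|y|/w\}$.
\end{lmm}

\noindent{\it Proof:}
Let $l$ be a large constant. Apply Lemma \ref{lem:skel} with $i=k$, $\ell=2T$,
$\rho=w_{k+l}+1$, $b=\infty$, and
$$
\theta=1/(2a),\qquad p=1/\rho,\qquad\gamma=(R+1)l/T .
$$
There are at most $Ce^{Rl}$ labels. Put $X_c=F^{3w_{k+l}}(c+2\Pi_k)$. By (\ref{eq:Yc}) and
the inequalities of Harris and Jensen,
$$
\E e^{\theta M_c}\le e^{\theta\E(U+U')}\,\E e^{\theta X_c}\lesssim\E e^{\theta X_c}.
$$
By (\ref{eq:tail}), $\E e^{X_c/a}\lesssim1$. So the top labels contribute at most
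$Ce^{Rl-2(R+1)l}$ to (\ref{eq:skel}). For a side label, (\ref{eq:max}) at level $k+l$ gives
$\E(X_c)_->2^la$. By Lemma \ref{lem:ehr}(c), these labels contribute at most
$C\exp\{(2R+1)l-c2^l\}$. Thus (\ref{eq:skel}) holds for large $l$. Finally
$\rho\lesssim w$.
\qed

For $i\le k$, let $M_i(t,y)=\ln\sum Z(z,z')$, the sum being over $z\in D_i$ and
$z'\in(t,y)+D_i$. As in the last proof, for $\theta>0$,
\begin{equation}\label{eq:cell}
\E e^{\theta M_i(t,y)}\le e^{\theta(\E(U+U')+2\ln|D_i|)}\,\E e^{\theta F((t,y)+2\Pi_i)} .
\end{equation}
By Lemma \ref{lem:conf} and Jensen's inequality, for $0<\epsilon\le1/2$,
\begin{equation}\label{eq:cell2}
\E e^{\epsilon M_i(t,y)/a}\le\exp\{\epsilon(C+Ct/T-c|y|/w)\}.
\end{equation}
A union bound over translates of $D_k$ gives the following, for each $K$. With probability
at least $1-C_Ke^{-c\lambda}$,
\begin{equation}\label{eq:upper}
F(u,v)\le\lambda a-ca|y|/w\quad\text{if }v-u=(s,y),\ s\le KT,\text{ and $u$ or $v$ is in }D_k^K .
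\end{equation}

\begin{lmm}\label{lem:def}
There is $c_0>0$ such that $\E F(s,y)\le-c_0a$ for all $y$ and all $s\in[2T,8T]$.
\end{lmm}

\noindent{\it Proof:}
For $x\in(2\Z)^d$ put $X(x)=F((0,x),(2s,x))$. By reflection, $\E X(0)\ge2\E F(s,y)$. Also
$\E|X(0)|\le C_1a$. Concatenate the vector of (\ref{eq:boost}), its reflection, and a
bounded number of pairs of links. We find that $X(x)\ge(4C_1+1)a$ on an event of
probability at least $c$ that depends only on the weights within distance $6w$ of $x$.

Among a bounded number of well separated points $x$, one of these events occurs with
probability at least $3/4$. On the other hand $X(0)\le4C_1a$ with probability at least
$3/4$. Hence $\E|X(x)-X(0)|\ge ca$ for some $x$ with $|x|\lesssim w$.

Stack $B$ independent copies of the pair $(X(0),X(x))$ in time. By the
Marcinkiewicz--Zygmund inequality, the larger of the two sums has mean at least
$B\,\E X(0)+c\sqrt B\,a$. By (\ref{eq:links}), both columns can be joined to common
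endpoints at a mean cost $Ca$. Since mean free energies are nonpositive,
$B\,\E X(0)+c\sqrt B\,a\le Ca$. Choose $B$ large.
\qed

\subsection{Shorter scales allow higher speeds}

Let $\nu_k=w_k/T_k\le1$.

\begin{lmm}\label{lem:speed}
For every $l\ge1$ and all large $R$-regular $k$, there is an $R'$-regular level
$j\in[k-2l,k-l]$ with $\nu_j\ge c2^{cl}\nu_k$.
\end{lmm}

\noindent{\it Proof:}
Let $t_k$ be the power of $2$ in $[2T,4T)$. Sample a path from the point-to-line polymer
measure of length $n$, where $n\to\infty$ along powers of $2$. We claim that there are
constants $C,c,\delta$ and a power $B$ of $2$ such that, with probability tending to one:
\begin{itemize}
\item[(i)] the average displacement over the consecutive blocks of length $t_k$ is at most
$Cw$;
\item[(ii)] at least a fraction $\delta$ of the consecutive blocks of length $Bt_k$ are
{\it bent}, meaning that at some multiple of $t_k$ the path is at distance at least $cw$
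from the chord of the block.
\end{itemize}
Since $F_n/n\to0$ in probability, it suffices to show that the total weight of the paths
violating (i) or (ii) has an exponentially small moment of some order $\theta\le1$. We cut
paths at deterministic times, round the positions to a grid, and use the subadditivity of
$x\mapsto x^\theta$. The resulting factors are independent.

For (i), use a grid of mesh comparable to $w$. By (\ref{eq:cell2}), the sum over the grid of
$e^{c|y|/w}\,\E e^{M_k(t_k,y)/(2a)}$ is bounded, for small $c$. So the paths with average
displacement above $Cw$ have a moment of order $1/(2a)$ at most $e^{-n/t_k}$, if $C$ is
large.

For (ii), take $i=k-r$ with $r$ a constant so large that
$\E(U+U')+2\ln|D_i|\le c_0a/2$, and that $X=F((t_k,y)+2\Pi_i)$ falls under Lemma
\ref{lem:def}. There is $\epsilon\in(0,1/2]$ such that
\begin{equation}\label{eq:loss}
\E e^{\epsilon M_i(t_k,y)/a}\le e^{-c}\qquad\text{for all }y .
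\end{equation}
By (\ref{eq:cell}), it is enough to check that $\E e^{\epsilon X/a}\le e^{-3\epsilon c_0/4}$.
If $\E X_-\ge Ka$ for a large constant $K$, this follows from Lemma \ref{lem:ehr}(c) and
Jensen's inequality. Otherwise $|X|/a$ has a bounded exponential moment, by
(\ref{eq:tail}) and Lemma \ref{lem:ehr}(a). The bound then follows for small $\epsilon$ from
$\E X\le-c_0a$.

Use a grid of mesh $\rho=2\lfloor w_i/8\rfloor\ge cw$, and take $\rho$ as the threshold in the
definition of a bent block. Consider a block of length $Bt_k$ whose endpoints are rounded to
$0$ and $y$. If it is not bent, then at each multiple of $t_k$ the path is in a translate of
$D_i$ determined by $y$. By (\ref{eq:loss}), the weight of such paths has a moment of order
$\epsilon/a$ at most $e^{-cB}$. By (\ref{eq:cell2}), the weight of all paths has a moment at
most $\exp\{\epsilon(CB-c|y|/w)\}$.

Sum over $y$. For large $B$, unbent blocks give at most $e^{-cB/2}$, and arbitrary blocks at
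most $e^{CB}$. So the paths violating (ii) have a moment at most
$$
\big(2e^{\delta CB-(1-\delta)cB/2}\big)^{n/(Bt_k)} .
$$
This is exponentially small for small $\delta$ and large $B$, and the claim is proved.

Apply the claim with $R'$ in place of $R$. We obtain one path satisfying (i) and (ii) at $k$
and at all the $R'$-regular levels in $[k-2l,k-l]$. Let $j$ be one of these levels. By (i) and
(ii), the average Euclidean norm of the velocities of the blocks of length $t_j$ is
comparable to $\nu_j$. This average can only decrease when dyadic blocks are merged. Hence
$\nu_j\ge c\nu_k$.

Given $s>0$, let $J(t)$ be the average of $(s^2+\|V\|_2^2)^{1/2}$ over the velocities $V$ of
the blocks of length $t$. By convexity, $J$ is nonincreasing along powers of $2$. Suppose that
$\nu_j\in[s,2s]$. Then $J(t_j)\lesssim s$ by (i). By (i) and (ii), a fraction $\delta/2$ of the
blocks of length $Bt_j$ are bent and have all their $B$ velocities bounded by $Cs$. In a bent
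block, these velocities are not all within $cs$ of their mean. Strict convexity gives
$$
J(t_j)-J(Bt_j)\ge cs .
$$
The $t_j$ are distinct, so only boundedly many of our levels have $\nu_j\in[s,2s]$. There are
at least $l/2$ such levels in all, and each has $\nu_j\ge c\nu_k$. The lemma follows.
\qed

\begin{lmm}\label{lem:fast}
Let $K\ge2$. For large $R$-regular $k$, the maximum of $F(u,v)_-$ over all $u,v\in D_k^K$ with
$v$ later than $u$ by at least $T/K$ has $\psi_2$-norm at most $K^Ca$.
\end{lmm}

\noindent{\it Proof:}
By Lemma \ref{lem:speed} there is an $R'$-regular $j$ with $k-j\lesssim\ln K$,
$\nu_j\ge C_1K^2\nu_k$ and $T_j\le T/(C_1K)$, where $C_1$ is a large constant. By
(\ref{eq:links}) with $m=\lceil3Kw/w_j\rceil$, any displacement $|y|\le3Kw$ is produced by at
most $K^C$ links of level $j$, in time at most $T/(2K)$. Up to $3KT$ further units of time can be
filled by $K^C$ links. So $\|F(s,y)_-\|_{\psi_2}\le K^Ca$ for $T/(2K)\le s\le3KT$ and
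$|y|\le3Kw$.

Cover $D_k^K$ by $K^C$ translates of $D_j$. For $u\in c+D_j$ and $v\in c'+D_j$ we have
$F(u,v)\ge F(c+\Pi_j,c'-\Pi_j)-U-U'$, and the result follows.
\qed

\subsection{Proofs of Theorems \ref{th:main} and \ref{th:Zn}}

The remaining ingredient is equicontinuity.

\begin{prop}\label{prop:mod}
For all $K\ge2$ and $\delta>0$ there is $r$ such that, for large $R$-regular $k$, the following
holds with probability at least $1-\delta$. If $u,e\in D_k^K$, if $e$ is later than $u$ by at
least $T/K$, and if $u'-u$ and $e'-e$ belong to $D_{k-r}$, then
$$
|F(u',e')-F(u,e)|\le\delta a .
$$
\end{prop}

We finish the proofs of the theorems first.
\medskip

\noindent{\it Proof of Theorem \ref{th:main}.}
(1) Proposition \ref{prop:poly} gives $T^c\le a$. Gaussian concentration and (\ref{eq:boost})
give $a^2\lesssim T$. Lemma \ref{lem:box} gives $w\to\infty$. Lemma \ref{lem:speed} gives
$\nu_k\lesssim2^{-cl}$ for every $l$ and all large $k$, so $w/T\to0$.

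(2) By Lemma \ref{lem:fast} and (\ref{eq:upper}), the supremum of $|\cL_k|$ on each compact set is
tight. By regularity, $T_{k-r}\ge e^{-Rr}T$ and $w_{k-r}\ge e^{-Rr}w$. So Proposition
\ref{prop:mod} gives asymptotic equicontinuity, and the Arzel\`a--Ascoli theorem applies.

(3) At any intermediate time, $Z(u,e)=\sum_zZ(u,z)Z(z,e)$. Replacing the sum by its largest term
changes the logarithm by $O(\ln T)=o(a)$. By (\ref{eq:upper}) and Lemma \ref{lem:fast}, with
probability close to one the best $z$ lies in $D_k^{K'}$ for a large constant $K'$, uniformly over
macroscopic compact sets. The bound (\ref{eq:upper}) also passes to the limit. So the identity holds
for $\cL$.

(4) These properties pass from the lattice to the limit, by continuity.

(5) The moments are finite by (\ref{eq:tail}) and Lemma \ref{lem:fast}. Fix $(s,x;t,y)$. Take an
$R'$-regular level $j$, with $k-j$ bounded, such that $T_j+1\le(t-s)T/4$. Place the vector given by
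(\ref{eq:boost}) at level $j$ in the middle of the time interval. Join it to the two endpoints by
Lemma \ref{lem:fast}. The three parts are independent, and $K$ in (\ref{eq:boost}) is arbitrary.
Hence $\cL(s,x;t,y)$ is unbounded above.

Apply the same construction to many disjoint spatial translates, and keep the first one whose middle
part is favourable. This shows that
\begin{equation}\label{eq:sup}
\sup_x\cL(0,x;1,x)=\infty\qquad\text{a.s.}
\end{equation}
Suppose that $\cL$ is Gaussian. Then $\cL(0,x;2,z)-\cL(0,x;1,y)-\cL(1,y;2,z)$ is Gaussian and
nonnegative, hence deterministic. Subtract these expressions for two values of $y$ and use
independence. We see that changing either space argument of $\cL(0,\cdot\,;1,\cdot)$ changes it by
a deterministic amount. By translation invariance, $\cL(0,x;1,x)$ does not depend on $x$. This
contradicts (\ref{eq:sup}).
\qed

\noindent{\it Proof of Theorem \ref{th:Zn}.}
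We have $F_n=\max_yF(n,y)+o(a)$. By (\ref{eq:upper}) and Lemma \ref{lem:fast}, the maximizer is of
order $w$, and $|F_n|/a$ has uniformly exponential tails. This gives convergence in law and of all
moments. The limit is finite and at least $\cL(0,0;t,0)$, so it is not deterministic. The last
assertion follows by passing to subsequences.
\qed

\noindent{\it Proof of Proposition \ref{prop:mod}.}
It suffices to prove $F(u',e)\ge F(u,e)-\delta a$. Indeed, $u$ and $u'$ can be exchanged, after
enlarging $K$. The other endpoint is handled by time reversal, which changes $F$ only by two weights,
uniformly $o(a)$.

By Lemma \ref{lem:fast} and (\ref{eq:upper}), there are $C_1$ and $K'$, depending on $K$ and $\delta$,
such that the following holds with probability at least $1-\delta/2$. For all $u,e$ as in the statement
and all intermediate $z$,
\begin{equation}\label{eq:apriori}
F(u,e)\ge-C_1a,\qquad F(u,z),\,F(z,e)\le C_1a,
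\end{equation}
and $F(u,z)+F(z,e)\ge-2C_1a$ implies $z\in D_k^{K'}$. Constants below may depend on $C_1$ and $K'$.

Let $l$ be large and put $j=k-l$. Since $T_j\ge e^{-Rl}T$, Lemma \ref{lem:speed} provides an
$R'$-regular level $i$ with $2l\le k-i\le Cl$ and
\begin{equation}\label{eq:fastenough}
\nu_i\ge w/T_j .
\end{equation}
Put $\Delta=200dT_i$. Cover $D_k^{K'}$ by $e^{Cl}$ translates of $D_i$, and call their centres
{\it nodes}. With probability tending to one as $l\to\infty$, uniformly in large $k$, the following
hold at all nodes.
\begin{itemize}
\item[(a)] The variables $U,U'$ of level $i$ are at most $l^2a_i$.
\item[(b)] $F(z,z')\le l^2a_i-ca_i|y|/w_i$ whenever $z\in D_k^{K'}$ and $z'-z=(\Delta,y)$.
\item[(c)] $F(z,z')\ge-l^Ca_i$ whenever $z,z'$ lie in the translate of $D_i^{l^3}$ around a node and
$z'$ is later than $z$ by at least $T_i$.
\item[(d)] For two nodes $c,c'$ whose times differ by at most $T_j+2T_i$, put
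$$
X=F(c-\Pi_i,c'+\Pi_i),\qquad X'=F(c+\Pi_i,c'+3\Pi_i).
$$
If $X\ge-4C_1a$, then $X'\ge X-2^{-l/4}a$.
\end{itemize}
Items (a), (b) and (c) follow by union bounds from Lemma \ref{lem:conn}, (\ref{eq:upper}) and Lemma
\ref{lem:fast}, all applied at level $i$.

For (d), both $X$ and $X'$ have the law of the same $q(G)$, with $q$ convex. By (\ref{eq:tail}) at level
$j$, we have $q(x)\lesssim a_j(1+x^2)$ for $x\ge0$. Put $x_0=2^{l/8}$. If $q(x_0)<-4C_1a$, then
$\IP(X\ge-4C_1a)\le\IP(G>x_0)$. Otherwise $q(2^{l/2})-q(x_0)\lesssim a$. By convexity the slope of $q$
on $[-x_0,x_0]$ is then at most $C2^{-l/2}a$, so $q(x_0)-q(-x_0)\le2^{-l/4}a$. In both cases a given pair
violates (d) with probability at most $4\IP(G>x_0)$. This is summable over the $e^{Cl}$ pairs.

Assume (\ref{eq:apriori}) and (a)--(d), and fix $u,e$. Let $n=\lfloor T_j/\Delta\rfloor$. Splitting
$Z(u,e)$ at the first $n$ multiples of $\Delta$ after $u$, we find points $z_0=u,z_1,\dots,z_n$ with
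$$
F(u,e)\le\sum_{b=1}^nF(z_{b-1},z_b)+F(z_n,e)+o(a).
$$
All these points lie in $D_k^{K'}$, and the sum is at least $-3C_1a$. Let $y_b$ be the displacement from
$z_{b-1}$ to $z_b$. By (b),
$$
\sum_b|y_b|\lesssim l^2nw_i+w_ia/a_i .
$$
Superadditivity gives $w_ia/a_i\le w$, and (\ref{eq:fastenough}) gives $w\lesssim nw_i$. Hence
$|y_b|\le l^3w_i/2$ for some $b$. For this $b$, by (b) again,
\begin{equation}\label{eq:split}
F(u,e)\le F(u,z_{b-1})+l^2a_i+F(z_b,e)+o(a).
\end{equation}
Choose nodes with $u\in c+D_i$ and $z_{b-1}\in c'+D_i$. By (a), (\ref{eq:split}) and (\ref{eq:apriori}),
$$
X\ge F(u,z_{b-1})-2l^2a_i\ge-4C_1a .
$$
Now let $u'\in u+D_i\subset c+D_i^4$. We go from $u'$ to $c+\Pi_i$, then to $c'+3\Pi_i$, then to $z_b$,
then to $e$. The three first parts are controlled by (a), (d) and (c) respectively. The choice of
$\Delta$ ensures that $z_b$ is later than $c'+3\Pi_i$ by at least $T_i$. Together with
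(\ref{eq:split}), this gives
$$
F(u',e)\ge F(u,e)-2^{-l/4}a-l^Ca_i-o(a).
$$
Since $a_i\le4^{-l}a$, the error is less than $\delta a$ when $l$, and then $k$, are large. The
proposition holds with any $r\ge Cl$.
\qed

\end{document}
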